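\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\bf Subadditivity of Dirichlet frequencies and\\
optimal eigenvalue ratios in tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^n$ be any open set with $n\ge1$. Denote by $\lambda_k$ and $\mu_k$
the Dirichlet and Neumann eigenvalues of $-\Delta+V$ in $\Omega$, where $V\ge0$.
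For all $k,l\ge1$ we prove
$$
\sqrt{\lambda_{k+l}}\le\sqrt{\lambda_k}+\sqrt{\lambda_l}
\qquad\mbox{and}\qquad
\sqrt{\mu_{k+l}}\le\sqrt{\mu_k}+\sqrt{\lambda_l}.
$$
The first inequality extends the one-dimensional Ashbaugh--Benguria bound
$\lambda_j\le\lceil j/m\rceil^2\lambda_m$ to every dimension. The second contains
Friedlander's inequality. For domains in a straight tube, with eigenvalues measured from
the bottom of the spectrum of the tube, we show that $\lceil j/m\rceil^2$ is the optimal
constant for every pair $j>m$. Subadditivity also holds, after a shift, in hyperbolic
spaces and in spheres of dimension at least three.
\end{abstract}

\section{Introduction}

We begin with the classical bounds for ratios of eigenvalues on an interval.
To fix notation, let $\Omega\subset\R^n$ be a nonempty open set and let
$0\le V\in L^1_{\rm loc}(\Omega)$. All function spaces are complex. Put
\begin{equation}\label{minmax}
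\lambda_k:=\inf_{\substack{E\subset C_c^\infty(\Omega)\\ \dim E=k}}\
\max_{0\ne u\in E}\frac{\int_\Omega(|Du|^2+V|u|^2)\,dx}{\int_\Omega|u|^2\,dx},
\qquad k\ge1,
\end{equation}
and define $\mu_k$ in the same way with
$\{u\in W^{1,2}(\Omega):V|u|^2\in L^1(\Omega)\}$ in place of $C_c^\infty(\Omega)$.
If $\Omega$ is bounded, the $\lambda_k$ are the Dirichlet eigenvalues of $-\Delta+V$,
counted with multiplicity. If $\Omega$ is also Lipschitz, the $\mu_k$ are the Neumann
eigenvalues, and $\mu_1=0$ when $V=0$. A domain is a nonempty connected open set.

When $\Omega$ is a bounded interval and $V$ is integrable, Ashbaugh--Benguria \cite{AB89}
proved that
\begin{equation}\label{AB}
\lambda_j\le\Big\lceil\frac jm\Big\rceil^2\lambda_m\qquad\forall\, j>m\ge1,
\end{equation}
and that none of these constants can be lowered. Their argument has two steps. A Pr\"ufer
transformation gives $\lambda_k\le k^2\lambda_1$. Applied on each of the $m$ nodal
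intervals of the $m$-th eigenfunction, this gives $\lambda_{km}\le k^2\lambda_m$.

Now let $n\ge2$ and $V=0$. Ratios of consecutive eigenvalues have been studied since the
work of Payne--P\'olya--Weinberger \cite{PPW}. The ball maximizes $\lambda_2/\lambda_1$ by
\cite{AB92}, and the recent preprint \cite{HSZZ} shows that in the plane its value
$2.538\ldots$ bounds every ratio $\lambda_{m+1}/\lambda_m$. Much less is known about
$\lambda_{km}/\lambda_m$. The second step above is no longer available, because the $m$-th
eigenfunction may have only two nodal domains. Ashbaugh \cite[p.~15]{A99} asked whether its
conclusion survives, that is, whether
\begin{equation}\label{Ash}
\sup_\Omega\frac{\lambda_{km}}{\lambda_m}\le\sup_\Omega\frac{\lambda_k}{\lambda_1},
\end{equation}
where $\Omega$ runs over the bounded domains of $\R^n$. This is true for $m=2$; see \cite{AB93}.

Recently, He--Tang--Zhang \cite{HTZ} disproved \eqref{Ash}. For each $m\ge3$ they found a
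planar domain with $\lambda_{2m}>\frac{13}5\lambda_m$. In the other direction, Yang's
inequality \cite{Y,A02} reads in the plane as
\begin{equation}\label{Yang}
\sum_{i<j}(\lambda_j-\lambda_i)(\lambda_j-3\lambda_i)\le0 .
\end{equation}
It yields $\lambda_{2m}\le(3+3/\sqrt2)\lambda_m$, but not $\lambda_{2m}\le4\lambda_m$; see
Remark \ref{rem}\,(i). Two questions remain. Does \eqref{AB} itself hold without
Sturm's oscillation theorem? Is there a class of domains of dimension $n\ge2$ in which
the optimal bound for every eigenvalue ratio can be found?

We answer both questions affirmatively. The first answer follows from a stronger fact: the
frequencies $\sqrt{\lambda_k}$ form a subadditive sequence.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^n$ be a nonempty open set with $n\ge1$, and let
$0\le V\in L^1_{\rm loc}(\Omega)$. For all $k,l\ge1$ we have
\begin{equation}\label{DD}
\sqrt{\lambda_{k+l}}\le\sqrt{\lambda_k}+\sqrt{\lambda_l}
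\end{equation}
and
\begin{equation}\label{ND}
\sqrt{\mu_{k+l}}\le\sqrt{\mu_k}+\sqrt{\lambda_l}.
\end{equation}
In particular, \eqref{AB} holds. If $n\ge2$, $V=0$ and $\Omega$ is a bounded Lipschitz
domain, then \eqref{DD} and \eqref{ND} are strict.
\end{thm}

On an interval with $V=0$, both \eqref{DD} and \eqref{ND} are equalities for all $k,l$.
For bounded $\Omega$ and $V=0$, the case $k=1$ of \eqref{ND} is the inequality
$\mu_{l+1}\le\lambda_l$ of Friedlander \cite{Fr} and Filonov \cite{Fi}.

For the second question we consider domains in a tube $\R\times\Sigma$. The Dirichlet
spectrum of the tube starts at the first eigenvalue of $\Sigma$, and we measure eigenvalues
from there.

\begin{thm}\label{thm:tube}
Let $n\ge2$ and $V=0$. Let $\Sigma\subset\R^{n-1}$ be a bounded domain with first Dirichlet
eigenvalue $\nu$.
\begin{enumerate}
\item[(i)] For every nonempty bounded open set $\Omega\subset\R\times\Sigma$ we have
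$\lambda_1>\nu$ and
$$
\sqrt{\lambda_{k+l}-\nu}\le\sqrt{\lambda_k-\nu}+\sqrt{\lambda_l-\nu}\qquad\forall\,k,l\ge1.
$$
\item[(ii)] For all $j>m\ge1$,
\begin{equation}\label{sharp}
\sup\Big\{\frac{\lambda_j(\Omega)-\nu}{\lambda_m(\Omega)-\nu}:\
\Omega\subset\R\times\Sigma\mbox{ is a bounded domain}\Big\}=\Big\lceil\frac jm\Big\rceil^2 .
\end{equation}
The supremum is attained if and only if $m$ divides $j$.
\item[(iii)] If a domain attains the supremum for $m=1$ and some $j\ge2$, then it coincides
with a right cylinder $I\times\Sigma$ up to a set of capacity zero.
\end{enumerate}
\end{thm}

Thus the analogue of \eqref{Ash} is true in every tube, for all $k$ and $m$.

Subadditivity also holds in curved spaces. For an open set $\Omega$ in a Riemannian
manifold, define $\lambda_k$ by \eqref{minmax} with $V=0$, using the Riemannian gradient
and volume.

\begin{thm}\label{thm:mfd}
Let $\Omega$ be a nonempty open subset of a Riemannian manifold. Suppose that
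$\kappa\in\R$ and a real function $h\in C^\infty(\Omega)$ satisfy
\begin{equation}\label{hcond}
|\nabla h|=1\quad\mbox{and}\quad
\tfrac14(\Delta h)^2-\tfrac12|\nabla^2h|^2-\tfrac12\Ric(\nabla h,\nabla h)\ge\kappa
\quad\mbox{in }\Omega.
\end{equation}
Then $\lambda_1\ge\kappa$ and
\begin{equation}\label{mfd}
\sqrt{\lambda_{k+l}-\kappa}\le\sqrt{\lambda_k-\kappa}+\sqrt{\lambda_l-\kappa}
\qquad\forall\,k,l\ge1.
\end{equation}
Moreover, \eqref{mfd} holds for every nonempty open subset of
\begin{enumerate}
\item[(a)] a Riemannian product $\R\times N$, with $\kappa=0$;
\item[(b)] the hyperbolic space $\mathbb H^n$, $n\ge2$, with $\kappa=(n-1)^2/4$;
\item[(c)] the unit sphere $\mathbb S^n$, $n\ge3$, with $\kappa=-(n-1)/2$.
\end{enumerate}
\end{thm}

The next remark compares these bounds with earlier ones and says which are optimal.

\begin{rem}\label{rem}
(i) Let $n=2$, $V=0$ and $z=\lambda_{2m}/\lambda_m>3$. In \eqref{Yang} with $j=2m$, each of
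the first $m$ terms is at least $(z-1)(z-3)\lambda_m^2$, and each other term is at least
$-z^2\lambda_m^2/3$. Hence $z\le3+3/\sqrt2=5.12\ldots$. On the other hand, for $m\ge8$
the list consisting of $m$ copies of $1$, then $m-1$ copies of $5/2$, and then $9/2$
satisfies \eqref{Yang} for all $j\le2m$, as well as the bound of \cite{HSZZ}. So these
results do not imply the bound $\lambda_{2m}\le4\lambda_m$ of Theorem \ref{thm:main}.

(ii) We do not determine the best constant in $\lambda_{2m}\le C\lambda_m$ over all $m$ and
all planar domains. By \cite{HTZ} and Theorem \ref{thm:main} it lies in $(13/5,4]$. For
$n\ge3$, Yang's inequality already gives a constant below $4$ for this ratio. In dimensions
$n\ge2$, the optimality that we prove concerns the shifted eigenvalues of Theorem
\ref{thm:tube}.

(iii) Taking $l=1$ gives
$$
\lambda_{k+1}-\lambda_k\le2\sqrt{\lambda_1\lambda_k}+\lambda_1,\qquad
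\mu_{k+1}-\mu_k\le2\sqrt{\lambda_1\mu_k}+\lambda_1 .
$$
Dirichlet gap bounds of this order in $k$ appear in Chen--Zheng--Yang \cite{CZY}. For
Neumann gap bounds obtained from commutators, see Levitin--Parnovski \cite{LP}.

(iv) In case (a) with $N$ closed and connected, \eqref{mfd} is an equality for
$\Omega=(0,L)\times N$ once $L$ is large in terms of $k+l$ and $N$. In case (c) it is an
equality for $\Omega=\mathbb S^3$ and $k=l=1$. In case (b), the same shift occurs in the
inequality of Cheng--Yang \cite{CY}; we make no claim of optimality there.
\end{rem}

We deduce Theorems \ref{thm:main}--\ref{thm:mfd} from one statement about quadratic forms.
Let $X$ be a measure space, and write $\langle u,v\rangle=\int_Xu\bar v$ and
$\|u\|^2=\langle u,u\rangle$. Let $h:X\to\R$ be measurable. Let
$\cD_0\subset\cD\subset L^2(X)$ be infinite-dimensional subspaces, each invariant under
multiplication by $e^{ish}$ for all $s\in\R$. Suppose that a linear map $T:\cD\to L^2(X)$
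and a Hermitian quadratic form $\cR$ on $\cD$ satisfy

\smallskip
(H1) $T(e^{ish}u)=e^{ish}(Tu+isu)$ for all $u\in\cD$ and $s\in\R$;

(H2) $\langle Tu,v\rangle+\langle u,Tv\rangle=0$ for all $u\in\cD$ and $v\in\cD_0$;

(H3) $\cR(e^{ish}u)=\cR(u)\ge0$ for all $u\in\cD$ and $s\in\R$.

\smallskip\noindent
Set
$$
\cQ_s(u):=\|Tu\|^2+\cR(u)-s^2\|u\|^2 .
$$
Let $\tau_k$ be the infimum of all $s>0$ such that $\cQ_s$ is negative definite on some
$k$-dimensional subspace of $\cD$. Define $\sigma_k$ in the same way with $\cD_0$. Thus
$\tau_k^2$ and $\sigma_k^2$ are the min-max values of $\cQ_0$ on $\cD$ and on $\cD_0$.

\begin{thm}\label{thm:abs}
Under (H1)--(H3), we have $\tau_{k+l}\le\tau_k+\sigma_l$ and
$\sigma_{k+l}\le\sigma_k+\sigma_l$ for all $k,l\ge1$.
\end{thm}

Section 2 derives Theorem \ref{thm:abs}, and a description of its equality cases, from key
Lemma \ref{lem:key}. That lemma is proved in Section 3. Section 4 contains the proofs of
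Theorems \ref{thm:main} and \ref{thm:mfd}, and Section 5 that of Theorem \ref{thm:tube}.

The new ingredient is an exact identity for the trial functions
$a\,e^{ibh}u+b\,e^{-iah}v$, in which each of two functions is modulated at the frequency of
the other. The identity gives both the energy bound and the linear independence of the
trial functions, so no nodal count is needed. Plane waves have been used before in this
subject. Filonov \cite{Fi} adjoins one plane wave to a space of Dirichlet eigenfunctions,
which corresponds to the limit $a\to0$ of our trial space. Modulated eigenfunctions occur
in the trace identities of Harrell--Stubbe \cite{HS} and in \cite{CZY}.

\section{Proof of Theorem \ref{thm:abs}}

Assume (H1)--(H3). Given $a,b>0$, $u\in\cD$ and $v\in\cD_0$, we write
\begin{equation}\label{fg}
f:=a\,e^{ibh}u+b\,e^{-iah}v,\qquad g:=e^{ibh}u-e^{-iah}v
\end{equation}
and
\begin{equation}\label{S}
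S:=e^{ibh}(Tu-iau)-e^{-iah}(Tv+ibv).
\end{equation}
Then $f,g\in\cD$ and $S\in L^2(X)$ depend linearly on the pair $(u,v)$.

\begin{lem}\label{lem:key}
For all $a,b>0$, $u\in\cD$ and $v\in\cD_0$,
\begin{equation}\label{key}
\cQ_{a+b}(f)+ab\,\big[\|S\|^2+\cR(g)\big]=(a+b)\big[a\,\cQ_a(u)+b\,\cQ_b(v)\big].
\end{equation}
\end{lem}

The proof is given in Section 3. As an illustration, take $h=x$ and $T=d/dx$ on an
interval, $u=a^{-1}\sin ax$ and $v=b^{-1}\sin bx$. Then $S=0$ and $f=\sin(a+b)x$.

\begin{proof}[Proof of Theorem \ref{thm:abs}]
Fix $a>\tau_k$ and $b>\sigma_l$. There are subspaces $E\subset\cD$ and $F\subset\cD_0$, of
dimensions $k$ and $l$, such that $\cQ_a$ is negative definite on $E$ and $\cQ_b$ is
negative definite on $F$. By \eqref{key} and (H3),
$$
\cQ_{a+b}(f)<0\qquad\forall\,(u,v)\in(E\times F)\setminus\{(0,0)\}.
$$
In particular $f\ne0$ for every such pair. So the linear map $(u,v)\mapsto f$ is injective
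on $E\times F$. Its image is a $(k+l)$-dimensional subspace of $\cD$ on which $\cQ_{a+b}$
is negative definite. Hence $\tau_{k+l}\le a+b$. Letting $a\downarrow\tau_k$ and
$b\downarrow\sigma_l$ gives the first inequality. The second is the first one with $\cD$
replaced by $\cD_0$.
\end{proof}

To study equality we add the following assumption.

\smallskip
(H4) $\cD_0$ is dense in $L^2(X)$, the form $\cQ_0$ is closed on $\cD$ and on $\cD_0$, and
$\cD$ with the form norm embeds compactly into $L^2(X)$.

\smallskip\noindent
Then $\tau_k^2$ and $\sigma_k^2$ are the eigenvalues of the self-adjoint operators $H$ and
$H_0$ associated with $\cQ_0$ on $\cD$ and on $\cD_0$.

\begin{lem}\label{lem:eq}
Assume (H1)--(H4). Suppose that $a:=\tau_k>0$, $b:=\sigma_l>0$ and
$\tau_{k+l-d+1}\ge a+b$ for some $d\in\{1,2\}$. Then there is a subspace of
$\ker(H-a^2)\times\ker(H_0-b^2)$, of dimension at least $d$, whose elements $(u,v)$ satisfy
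\begin{equation}\label{eq1}
S=0,\qquad\cR(g)=0,
\end{equation}
and also
\begin{equation}\label{eq2}
2if=Tg-i(b-a)g,\qquad u=e^{-ibh}\,\frac{f+bg}{a+b},\qquad v=e^{iah}\,\frac{f-ag}{a+b}.
\end{equation}
\end{lem}

\begin{proof}
Let $E$ be spanned by the first $k$ eigenfunctions of $H$, and $F$ by the first $l$
eigenfunctions of $H_0$. Consider the pairs $(u,v)\in E\times F$ for which $f$ is orthogonal
to the first $k+l-d$ eigenfunctions of $H$. They form a space of dimension at least $d$.
For each of them,
$$
\cQ_{a+b}(f)\ge0,\qquad\cQ_a(u)\le0,\qquad\cQ_b(v)\le0.
$$
So every term in \eqref{key} vanishes, which gives \eqref{eq1}. Since $u\in E$ and
$\cQ_a(u)=0$, expanding $u$ in eigenfunctions shows that $u\in\ker(H-a^2)$. Likewise
$v\in\ker(H_0-b^2)$.

By (H1),
$$
Tg-i(b-a)g=e^{ibh}(Tu+iau)-e^{-iah}(Tv-ibv)=S+2if.
$$
As $S=0$, this is the first formula in \eqref{eq2}. The other two come from solving
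\eqref{fg} for $u$ and $v$.
\end{proof}

\section{Proof of key Lemma \ref{lem:key}}

Write $c=a+b$. Every Hermitian quadratic form $q$ satisfies
\begin{equation}\label{par}
q(a\xi+b\eta)+ab\,q(\xi-\eta)=c\,[a\,q(\xi)+b\,q(\eta)],
\end{equation}
because the mixed terms on the left cancel.

\begin{proof}[Proof of Lemma \ref{lem:key}]
Put
$$
\phi=e^{ibh}u,\qquad\psi=e^{-iah}v,\qquad Y=e^{ibh}Tu,\qquad Z=e^{-iah}Tv.
$$
By (H1) we have $T\phi=Y+ib\phi$ and $T\psi=Z-ia\psi$. Therefore
$$
f=a\phi+b\psi,\qquad g=\phi-\psi,\qquad Tf=aY+bZ+iab\,g,\qquad S=Y-Z-if.
$$
From \eqref{par} and (H3) we get
\begin{equation}\label{k1}
\cR(f)+ab\,\cR(g)=c\,[a\,\cR(u)+b\,\cR(v)].
\end{equation}

Next we expand the two squares:
\begin{align*}
\|Tf\|^2+ab\|S\|^2
&=\big[\|aY+bZ\|^2+ab\|Y-Z\|^2\big]+ab\big[\|f\|^2+ab\|g\|^2\big]+2ab\,J,
\end{align*}
where
$$
J:=\re\big[\langle aY+bZ,ig\rangle-\langle Y-Z,if\rangle\big].
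$$
Applying \eqref{par} to both brackets gives
\begin{equation}\label{k2}
\|Tf\|^2+ab\|S\|^2
=c\,\big[a\|Tu\|^2+b\|Tv\|^2\big]+abc\,\big[a\|u\|^2+b\|v\|^2\big]+2ab\,J .
\end{equation}

It remains to compute $J$. Since $ag-f=-c\psi$ and $bg+f=c\phi$,
$$
J=\re\big[\langle Y,-ic\psi\rangle+\langle Z,ic\phi\rangle\big]
=c\,\re\Big(i\big[\langle Y,\psi\rangle+\langle\phi,Z\rangle\big]\Big).
$$
As $\phi\in\cD$ and $\psi\in\cD_0$, assumption (H2) yields
$$
0=\langle T\phi,\psi\rangle+\langle\phi,T\psi\rangle
=\langle Y,\psi\rangle+\langle\phi,Z\rangle+ic\,\langle\phi,\psi\rangle.
$$
Thus $J=c^2\re\langle\phi,\psi\rangle$, that is,
$$
2ab\,J=c^2\big[\|f\|^2-a^2\|u\|^2-b^2\|v\|^2\big].
$$
Insert this into \eqref{k2}. The coefficient of $\|u\|^2$ becomes $a^2bc-a^2c^2=-a^3c$, and
that of $\|v\|^2$ becomes $-b^3c$. Hence
$$
\|Tf\|^2-c^2\|f\|^2+ab\|S\|^2
=ca\big[\|Tu\|^2-a^2\|u\|^2\big]+cb\big[\|Tv\|^2-b^2\|v\|^2\big].
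$$
Adding \eqref{k1}, we obtain \eqref{key}.
\end{proof}

\begin{rem}
In $\R^n$ write $x=(x_1,x')$ and $D=(\partial_1,D')$, and take $h=x_1$ and $T=\partial_1$.
Without integration, the same computation gives the pointwise identity
\begin{align*}
&ca\,(|Du|^2-a^2|u|^2)+cb\,(|Dv|^2-b^2|v|^2)\\
&\qquad=|Df|^2-c^2|f|^2+ab\,(|S|^2+|D'g|^2)+2abc\,\partial_1\im\big(e^{icx_1}u\bar v\big).
\end{align*}
The last term integrates to zero as soon as one of $u$ and $v$ vanishes on the boundary.
This is why \eqref{ND} may contain one Neumann eigenvalue on its right-hand side.
\end{rem}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:mfd}}

We use the following form of Poincar\'e's inequality. If $\Omega\subset\R^n$ is bounded and
open, then for each $1\le r\le n$,
\begin{equation}\label{poinc}
\|w\|_{L^2(\Omega)}\le(\operatorname{diam}\Omega)\,\|\partial_rw\|_{L^2(\Omega)}
\qquad\forall\,w\in W^{1,2}_0(\Omega).
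\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $X=\Omega$, $h=x_1$, $T=\partial_1$ and
$$
\cR(u)=\int_\Omega(|D'u|^2+V|u|^2)\,dx,
$$
with $\cD_0=C_c^\infty(\Omega)$ and $\cD=\{u\in W^{1,2}(\Omega):V|u|^2\in L^1(\Omega)\}$.
Then (H1) is the product rule, and (H2) is the definition of the weak derivative.
Assumption (H3) holds because $D'h=0$ and $V\ge0$. Since $\sigma_k^2=\lambda_k$ and
$\tau_k^2=\mu_k$, Theorem \ref{thm:abs} gives \eqref{DD} and \eqref{ND}.

By induction, \eqref{DD} gives $\sqrt{\lambda_{Km}}\le K\sqrt{\lambda_m}$ for all $K\ge1$.
For $K=\lceil j/m\rceil$ we have $\lambda_j\le\lambda_{Km}$, and \eqref{AB} follows.

Now let $n\ge2$ and $V=0$, and let $\Omega$ be a bounded Lipschitz domain. For $k=1$, the
strict form of \eqref{ND} reads $\mu_{l+1}<\lambda_l$. Filonov \cite{Fi} proved this for
every domain of finite measure in $\R^n$, $n\ge2$, for which
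$W^{1,2}(\Omega)\subset L^2(\Omega)$ is compact.

In the remaining cases take $\cD_0=W_0^{1,2}(\Omega)$. Take $\cD=\cD_0$ for \eqref{DD}, and
$\cD=W^{1,2}(\Omega)$ for \eqref{ND} with $k\ge2$. Then (H1)--(H4) hold, and $a=\tau_k$ and
$b=\sigma_l$ are positive. Suppose that equality holds. Lemma \ref{lem:eq} with $d=1$ gives
a pair $(u,v)\ne(0,0)$ with $S=0$ and $D'g=0$. By \eqref{eq2} we have $D'f=0$ in the sense
of distributions in $\Omega$, and then $D'u=D'v=0$. By \eqref{poinc} with $r=2$ we get $v=0$.

In the Dirichlet case \eqref{poinc} also gives $u=0$, a contradiction. In the Neumann case,
$S=0$ and $v=0$ give $\partial_1u=iau$. As $\Omega$ is connected, $u=Ce^{iax_1}$ with
$C\ne0$. But $u$ is a Neumann eigenfunction with eigenvalue $a^2$. Testing its equation
with $x_1u$, we find
$$
0=\int_\Omega\big[\partial_1u\,\bar u+x_1(|Du|^2-a^2|u|^2)\big]\,dx=ia|C|^2|\Omega|,
$$
which is again a contradiction.
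\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
Take $\cD=\cD_0=C_c^\infty(\Omega)$. Write $\partial_hu=\nabla h\cdot\nabla u$ and
$\nabla'u=\nabla u-(\partial_hu)\nabla h$, and set
$$
Tu=\partial_hu+\tfrac12(\Delta h)\,u .
$$
Then (H1) holds because $|\nabla h|=1$, and (H2) holds because
$(Tu)\bar v+u\,\overline{Tv}=\operatorname{div}(u\bar v\,\nabla h)$.
An integration by parts gives
$$
\int_\Omega|Tu|^2
=\int_\Omega\Big[|\partial_hu|^2+\tfrac12\Delta h\;\partial_h|u|^2+\tfrac14(\Delta h)^2|u|^2\Big]
=\int_\Omega\big[|\partial_hu|^2-W|u|^2\big],
$$
where
$$
W:=\tfrac14(\Delta h)^2+\tfrac12\partial_h\Delta h .
$$
Bochner's formula and $|\nabla h|=1$ give
$\partial_h\Delta h=-|\nabla^2h|^2-\Ric(\nabla h,\nabla h)$. So \eqref{hcond} says that
$W\ge\kappa$. Since $\nabla'h=0$, the form
$$
\cR(u)=\int_\Omega\big[|\nabla'u|^2+(W-\kappa)|u|^2\big]
$$
satisfies (H3). Moreover $\cQ_0(u)=\int_\Omega(|\nabla u|^2-\kappa|u|^2)$. Thus
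$\sigma_k^2=\lambda_k-\kappa$, and \eqref{mfd} follows from Theorem \ref{thm:abs}.

In case (a), let $h$ be the coordinate on $\R$; then $W=0$. In case (b), let $h=\log x_n$
in the upper half-space model; then $\Delta h=1-n$ and $W=(n-1)^2/4$. In case (c), remove
two antipodal points $\pm p$ from $\Omega$. This does not change any $\lambda_k$, since
points have capacity zero. Let $h$ be the distance from $p$. Then $\Delta h=(n-1)\cot h$ and
\[
W=\frac{(n-1)(n-3)}4\cot^2h-\frac{n-1}2\ge-\frac{n-1}2. \qedhere
\]
\end{proof}

\begin{rem}
Inequality \eqref{DD} also holds for systems and with magnetic fields. Let $V$ be a locally
integrable, nonnegative Hermitian $M\times M$ matrix function, and let
$A=(A_1,A')\in L^2_{\rm loc}(\Omega,\R^n)$. Take $X=\Omega\times\{1,\dots,M\}$,
$\cD=\cD_0=C_c^\infty(\Omega,\C^M)$, $h=x_1$ and
$$
T=\partial_1-iA_1,\qquad\cR(u)=\int_\Omega\big(|(D'-iA')u|^2+Vu\cdot\bar u\big)\,dx.
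$$
Then (H1)--(H3) hold. In particular, \eqref{AB} is valid for matrix Schr\"odinger operators
on an interval.
\end{rem}

\section{Proof of Theorem \ref{thm:tube}}

Let $\nu=\nu_1<\nu_2\le\cdots$ be the Dirichlet eigenvalues of $\Sigma$, and let $\varphi>0$
be its first eigenfunction with $\|\varphi\|_{L^2(\Sigma)}=1$. Let
$\Omega\subset\R\times\Sigma$ be nonempty, bounded and open. Functions in
$W_0^{1,2}(\Omega)$ are extended by zero. Throughout this section
$$
\cD=\cD_0=W^{1,2}_0(\Omega),\qquad h=x_1,\qquad T=\partial_1,\qquad
\cR(w)=\int_\Omega(|D'w|^2-\nu|w|^2)\,dx.
$$
For $w\in\cD$ put $\alpha_w(t)=\int_\Sigma w(t,x')\varphi(x')\,dx'$. Then
$\alpha_w\in W^{1,2}(\R)$ and
\begin{equation}\label{slice}
\cR(w)\ge(\nu_2-\nu)\,\|w-\alpha_w\otimes\varphi\|^2_{L^2(\R\times\Sigma)} .
\end{equation}
For $w\in C_c^\infty(\Omega)$ this follows by expanding each $w(t,\cdot)$ in eigenfunctions
of $\Sigma$, and the general case follows by density. Hence (H1)--(H4) hold, and
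$\tau_k^2=\sigma_k^2=\lambda_k-\nu$. By \eqref{poinc} with $r=1$ we have $\sigma_1>0$.

We need two auxiliary lemmas. The first treats the equality cases.

\begin{lem}\label{lem:rigid}
Suppose that $\Omega$ is connected, and let $I=(t_0,t_1)$ be its projection to the $x_1$-axis.
\begin{enumerate}
\item[(i)] We have $\sigma_{k+l-1}<\sigma_k+\sigma_l$ for all $k,l\ge1$.
\item[(ii)] If $\sigma_2=2\sigma_1$, then $(I\times\Sigma)\setminus\Omega$ has capacity zero.
\end{enumerate}
\end{lem}

The second is a standard fact about opening small windows; its proof is in the appendix.
Fix $L>0$, $m\ge1$ and $y\in\Sigma$. Let $B_\varepsilon\subset\Sigma$ be the ball with
center $y$ and small radius $\varepsilon>0$. Set
$$
\Omega_0=\bigcup_{r=1}^m\big((r-1)L,rL\big)\times\Sigma,\qquad
\Omega_\varepsilon=\Omega_0\cup\bigcup_{r=1}^{m-1}\{rL\}\times B_\varepsilon .
$$
For $\varepsilon>0$, the set $\Omega_\varepsilon$ is a bounded domain in $\R\times\Sigma$.

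\begin{lem}\label{lem:approx}
For each $j\ge1$ we have $\lambda_j(\Omega_\varepsilon)\to\lambda_j(\Omega_0)$ as
$\varepsilon\to0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:tube}]
Part (i) follows from $\sigma_1>0$ and Theorem \ref{thm:abs}.

For (ii), put $K=\lceil j/m\rceil\ge2$. By (i) we have
$\sigma_j\le\sigma_{Km}\le K\sigma_m$, so the supremum in \eqref{sharp} is at most $K^2$.
Choose $L$ so large that $j^2\pi^2/L^2<\nu_2-\nu$. The eigenvalues of $(0,L)\times\Sigma$
are $\nu_q+p^2\pi^2/L^2$ with $p,q\ge1$, and those of $\Omega_0$ are the same numbers
repeated $m$ times. Thus, for $1\le p\le j$,
\begin{equation}\label{cyl}
\lambda_p\big((0,L)\times\Sigma\big)-\nu=\frac{p^2\pi^2}{L^2},\qquad
\lambda_p(\Omega_0)-\nu=\Big\lceil\frac pm\Big\rceil^2\frac{\pi^2}{L^2}.
\end{equation}
By the second formula and Lemma \ref{lem:approx}, the ratio in \eqref{sharp} for
$\Omega_\varepsilon$ tends to $K^2$. This proves \eqref{sharp}.

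If $j=Km$, the first formula in \eqref{cyl} shows that $(0,L)\times\Sigma$ attains the
supremum. If $j<Km$, then Lemma \ref{lem:rigid}\,(i) gives, for every bounded domain in the tube,
$$
\sigma_j\le\sigma_{Km-1}<\sigma_{(K-1)m}+\sigma_m\le K\sigma_m .
$$
So the supremum is not attained.

For (iii), suppose that $\sigma_j=j\sigma_1$ with $j\ge2$. By (i),
$$
j\sigma_1=\sigma_j\le\sigma_2+(j-2)\sigma_1\le j\sigma_1.
$$
Hence $\sigma_2=2\sigma_1$. As $\Omega\subset I\times\Sigma$, Lemma \ref{lem:rigid}\,(ii)
completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rigid}}

Let $a=\sigma_k$ and $b=\sigma_l$. We first describe the pairs
$(u,v)\in\ker(H-a^2)\times\ker(H-b^2)$ that satisfy \eqref{eq1} and \eqref{eq2}.

By \eqref{slice} we have $g=\alpha_g\otimes\varphi$, and so
$\partial_1g=\alpha_g'\otimes\varphi$. Extension by zero commutes with $\partial_1$ on
$W_0^{1,2}(\Omega)$, so \eqref{eq2} holds almost everywhere in the whole tube. It follows
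that $f$, and then $u$, is a function of $x_1$ times $\varphi$. That is,
$u=\alpha_u\otimes\varphi$.

The function $\alpha_u$ is continuous and vanishes outside $I$. Each $t\in I$ lies in an
open interval $I'$ such that $I'\times B\subset\Omega$ for some ball $B\subset\Sigma$. On
this product, the equation $-\Delta u=(a^2+\nu)u$ reduces to $-\alpha_u''=a^2\alpha_u$.
Therefore, for some $C\in\C$,
\begin{equation}\label{sine}
u(x)=C\sin\big(a(x_1-t_0)\big)\,\varphi(x')\qquad\mbox{for a.e. }x\in I\times\Sigma .
\end{equation}
If $C=0$, then $u=0$, and $S=0$ becomes $\partial_1(e^{ibx_1}v)=0$. By \eqref{poinc} this
forces $v=0$. So the linear map $(u,v)\mapsto C$ is injective, and these pairs form a space
of dimension at most one.

(i) If $\sigma_{k+l-1}\ge a+b$, then Lemma \ref{lem:eq} with $d=2$ gives a two-dimensional
space of such pairs. This is impossible.

(ii) Lemma \ref{lem:eq} with $k=l=d=1$ gives such a pair with $C\ne0$. Then $u$ is a first
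eigenfunction of the connected set $\Omega$, so it has no zero in $\Omega$. Since $\Omega$
projects onto $I$, the sine in \eqref{sine} has no zero in $I$. Hence $u$ has a continuous,
nowhere vanishing representative on $I\times\Sigma$. On the other hand, the quasi-continuous
representative of a function in $W_0^{1,2}(\Omega)$ vanishes quasi-everywhere outside
$\Omega$, and two quasi-continuous functions that agree almost everywhere in an open set
agree quasi-everywhere there; see \cite[Section 3.3]{HP}. Thus
$(I\times\Sigma)\setminus\Omega$ has capacity zero. \qed

\appendix
\section{Proof of Lemma \ref{lem:approx}}

By domain monotonicity, the limit
$\Lambda:=\lim_{\varepsilon\to0}\lambda_j(\Omega_\varepsilon)$ exists and
$\Lambda\le\lambda_j(\Omega_0)$. Let $U=(0,mL)\times\Sigma$. The first $j$ orthonormal
eigenfunctions of $\Omega_\varepsilon$ are bounded in $W_0^{1,2}(U)$. Along a sequence
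$\varepsilon\to0$ they converge weakly in $W_0^{1,2}(U)$ and strongly in $L^2(U)$. Their
limits are orthonormal and span a $j$-dimensional space $E$. By lower semicontinuity,
$$
\int_U|Dw|^2\,dx\le\Lambda\int_U|w|^2\,dx\qquad\forall\,w\in E.
$$
It suffices to show that $E\subset W_0^{1,2}(\Omega_0)$, since then
$\lambda_j(\Omega_0)\le\Lambda$.

Let $1\le r\le m-1$. The trace on $\{x_1=rL\}$ is a bounded linear map from
$W^{1,2}(\R^n)$ to $L^2(\R^{n-1})$. For a function in $W_0^{1,2}(\Omega_\varepsilon)$, this
trace vanishes outside $B_\varepsilon$. Passing to the weak limit, we see that every
$w\in E$ has zero trace on $\{x_1=rL\}$.

For small $\delta>0$, choose a smooth function $\eta_\delta(x_1)$ with values in $[0,1]$ and
$|\eta_\delta'|\le2/\delta$. We require that it vanish within distance $\delta$ of the points
$L,\dots,(m-1)L$ and equal $1$ at distance at least $2\delta$ from them. Then
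$\eta_\delta w\in W_0^{1,2}(\Omega_0)$. Since the traces of $w$ vanish, integration in $x_1$
gives
$$
\int_U|\eta_\delta'\,w|^2\,dx
\le16\sum_{r=1}^{m-1}\int_{\{|x_1-rL|<2\delta\}}|\partial_1w|^2\,dx\to0
\qquad\mbox{as }\delta\to0 .
$$
Hence $\eta_\delta w\to w$ in $W^{1,2}(U)$, and $w\in W_0^{1,2}(\Omega_0)$. \qed

\end{document}
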